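\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[paper=a4paper,margin=2.8cm]{geometry}
\usepackage{amssymb,amsmath,hyperref}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\re}{\mathbb{R}}
\newcommand{\dd}{\mathbb{D}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\bb}{\mathbf{B}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\inv}{^{-1}}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\newtheorem*{problem}{Problem}
\theoremstyle{remark}
\newtheorem{rmk}[prop]{Remark}
\numberwithin{equation}{section}

\title[Locally biholomorphic filled Julia sets]{When are the filled Julia sets of two H\'enon maps locally biholomorphic?}
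\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a complex H\'enon map is determined, up to iteration and conjugacy, by the trace of its filled Julia set on one holomorphic disk. More precisely, a conformal map between two disks which matches two such traces extends to a polynomial automorphism of $\cc^2$ conjugating iterates of the two maps. No hyperbolicity, periodicity or measure-theoretic assumption is made. This solves the extension problem which motivated the work of Dujardin, Favre and Gauthier on rational maps. The proof rests on a two-dimensional version of Levin's finiteness theorem and on an auxiliary differential equation.
\end{abstract}

\maketitle

\section{Introduction}

A small piece of the Julia set of a rational map says a great deal about the map. Building on the classical study of maps with equal Julia sets (see \cite{levin, LP}), Dujardin, Favre and Gauthier \cite{DFG} gave conditions under which a local biholomorphism between two Julia sets is a branch of an algebraic correspondence. These conditions were then considerably weakened by Ji and Xie \cite{JX}.

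The paper \cite{DFG} grew out of a question in two variables, which it leaves open (see Remark~1.1 there). Suppose that a local conformal map from the stable to the unstable manifold of a saddle point of a H\'enon map matches the slices of the two Green currents. Must it come from an algebraic symmetry of $\cc^2$? Here we answer this question as a special case of a general local rigidity theorem, valid for two arbitrary maps and two arbitrary disks.

Recall that a polynomial automorphism $f$ of $\cc^2$ is \emph{loxodromic} if its dynamical degree $d_f$ is larger than $1$. We denote by $K_f^+$ (resp.\ $K_f^-$) the set of points with bounded forward (resp.\ backward) orbit, and put $J_f^\pm=\partial K_f^\pm$. The Green function $G_f=\lim d_f^{-n}\log^+\norm{f^n}$ vanishes exactly on $K^+_f$. The Green currents are $T_f^+=dd^cG_f$ and $T_f^-=T^+_{f\inv}$.

\begin{theo}\label{thm:sets}
Let $f$ and $g$ be loxodromic automorphisms of $\cc^2$, and let $\alpha,\beta\colon\dd\to\cc^2$ be holomorphic maps such that
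\[\alpha\inv(K_f^+)=\beta\inv(K_g^+).\]
Assume that this set is neither empty nor equal to $\dd$. Then there exist a polynomial automorphism $h$ of $\cc^2$ and integers $a,b\geq1$ such that
\[\beta=h\circ\alpha\quad\text{and}\quad h\circ f^a=g^b\circ h.\]
\end{theo}

Conversely, any such $h$ maps $K_f^+$ onto $K_g^+$, so this is a complete classification. Unlike in dimension one, there are no exceptional maps and no multivalued correspondences. Restricting to lines, we get the following.

\begin{cor}\label{cor:open}
Let $U\subset\cc^2$ be a connected open set meeting $J_f^+$, and let $\sigma\colon U\to\cc^2$ be a holomorphic map with $\sigma\inv(K_g^+)=K_f^+\cap U$. Then $\sigma$ is the restriction of a polynomial automorphism conjugating an iterate of $f$ to an iterate of $g$.
\end{cor}

Earlier results of this kind are global. Lamy \cite{lamy} showed that two loxodromic automorphisms with the same Green function share an iterate; see \cite{vigny} for higher dimensions and \cite{dujardin} for the equilibrium measure. Cantat and Dujardin \cite{CD} proved that a biholomorphism of $\cc^2$ conjugating $f$ to $g$ is polynomial, which is also a consequence of Corollary~\ref{cor:open}.

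Theorem~\ref{thm:sets} is deduced from a statement about slices of Green currents.

\begin{theo}\label{thm:measures}
Let $f$ and $g$ be loxodromic, and let $\alpha,\beta\colon\dd\to\cc^2$ be holomorphic. If the measures $\alpha^*T_f^+$ and $\beta^*T_g^+$ are not mutually singular, then some positive iterates of $f$ and $g$ are polynomially conjugate. If in addition these measures have the same support, then the conclusion of Theorem~\ref{thm:sets} holds.
\end{theo}

For the pair $(f\inv,f)$, this settles the question of \cite{DFG}.

\begin{cor}\label{cor:reversible}
Let $f$ be a loxodromic automorphism.
\begin{enumerate}
\item Let $p$ be a saddle point, and let $\sigma$ be a biholomorphism from a disk in $W^s(p)$ to a disk in $W^u(p)$. Suppose that $\sigma$ carries the slice of $T^-_f$ to a nonzero measure equivalent to the slice of $T_f^+$. Then $\sigma$ extends to a polynomial automorphism $h$ with $h\circ f^{-a}=f^a\circ h$ for some $a\geq1$.
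\item If the slices of $T_f^+$ and $T_f^-$ on a holomorphic disk are nonzero and equivalent, then this disk is fixed pointwise by a polynomial involution $h$ with $h\circ f^{-a}=f^a\circ h$ for some $a\geq 1$. In particular it lies in an algebraic curve.
\end{enumerate}
\end{cor}

\begin{rmk}
The interest of this question came from the dynamical Manin--Mumford conjecture of Dujardin and Favre \cite{DF}, which was recently proved by Gauthier and Zhang \cite{GZ}. Their theorem concerns a single map and an algebraic curve containing infinitely many periodic points. We do not use it. Assertion (2) is a local, purely analytic counterpart, in which the algebraicity of the curve is part of the conclusion. In (1) we do not claim that $h^2=\mathrm{id}$, since $\sigma$ may be composed with any symmetry of $f$. The involution relevant to the conjecture is the one in (2).
\end{rmk}

Theorem~\ref{thm:measures} is proved in Section~\ref{sec:proof}. Following an idea of Levin--Przytycki \cite{LP} and Ji--Xie \cite{JX}, we zoom in at a typical point. A second zoom, at a saddle, produces an invariant entire curve in $\cc^2\times\cc^2$ along which the two Green functions are proportional. In \cite{DFG} the analogous curve is shown to be algebraic by means of Ahlfors currents. Here it is necessarily transcendental, and we argue differently. A dimension count, in the tradition of Siegel's lemma and of the jet differentials of \cite{GG}, shows that it satisfies an algebraic differential equation. A theorem of Brunella \cite{brunella} then forces it to lie in the graph of an automorphism.

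Both the invariance of this curve and the passage back to the original disks require a substitute for Levin's theorem \cite{levin}.

\begin{theo}\label{thm:levin}
Let $f$ be loxodromic, and let $\alpha_k,\beta_k\colon\dd\to\cc^2$ be holomorphic maps converging locally uniformly to the same map $\psi$, with $\psi^*T_f^+\neq0$. If $\alpha_k^*T_f^+$ and $\beta_k^*T_f^+$ have the same support for every $k$, then $\alpha_k=\beta_k$ for large $k$.
\end{theo}

This is proved in Section~\ref{sec:levin}. Levin's rescaling argument rules out a displacement in the unstable direction. The new difficulty is that $\beta_k$ could be obtained from $\alpha_k$ by sliding along stable manifolds, and we must show that such a motion is never holomorphic. Theorem~\ref{thm:sets} and the corollaries are derived in Section~\ref{sec:sets}.

We leave one case open. When $K^+$ has interior, a map preserving only $J^+$ might exchange the inside and the outside (compare \cite[\S5]{DFG}).

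\begin{problem}
Does Corollary~\ref{cor:open} hold for a local biholomorphism $\sigma$ which is only assumed to satisfy $\sigma\inv(J_g^+)=J_f^+\cap U$?
\end{problem}

\section{Proof of Theorem~\ref{thm:measures}}\label{sec:proof}

\subsection{Notation and conventions}
We normalize $dd^c$ by $dd^c\log\abs z=\delta_0$. The letter $C$ stands for a constant that may vary from one occurrence to the next. When only $f$ is involved we drop it from the notation. We freely replace $f$ and $g$ by iterates.

By \cite{FM}, after a polynomial conjugacy $f$ is a composition of $\ell$ maps $(x,y)\mapsto(P_n(x)-a_ny,x)$, $0\leq n<\ell$, where $P_n$ is monic of degree $k_n\geq2$ and $a_n\neq0$. We put $g$ in this form as well. Extend these data periodically, and define polynomials $x_n$ and numbers $D_n$, for $n\in\zz$, by
\[x_{-1}=y,\quad x_0=x,\quad x_{n+1}=P_n(x_n)-a_nx_{n-1},\qquad D_0=1,\quad D_{n+1}=k_nD_n.\]
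Each pair $(x_n,x_{n-1})$ is a system of polynomial coordinates. Moreover $x_{n+\ell}=x_n\circ f$ and $D_{n+\ell}=dD_n$.

The following facts are standard \cite{BS1,HOV}. The function $G$ is continuous and plurisubharmonic, it is pluriharmonic outside $K^+$, and $G\circ f=dG$. Let $B$ be either a bounded set, with $n\geq0$, or the set $K^-$, with $n\in\zz$. Then
\begin{equation}\label{eq:growth}
\abs{x_n}+\abs{x_{n-1}}\leq Ce^{D_nG}\quad\text{on }B.
\end{equation}
There is also $R>0$ such that, near every point of $B$ where $D_nG\geq R$,
\begin{equation}\label{eq:bottcher}
\abs{x_n}\asymp e^{D_nG},\quad \abs{x_{n-1}}\leq Ce^{D_nG/2},\quad D_nG=\log\abs{\varphi_n},\quad
\varphi_n=x_n\exp A_n\Big(\frac1{x_n},\frac{x_{n-1}}{x_n}\Big).
\end{equation}
Here $\varphi_n$ is the B\"ottcher function. The function $A_n$ is holomorphic near $0\in\cc^2$, depends only on $n$ modulo $\ell$, and satisfies $A_n(0,\cdot)=0$. In particular $\varphi_n=x_n+O(1)$. By \eqref{eq:growth}, a sequence of maps $f^{n_k}\circ\alpha_k$, with $\alpha_k$ taking values in $B$, is normal as soon as its Green functions are locally uniformly bounded.

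For a holomorphic map $\alpha$ from a plane domain to $\cc^2$ we write
\[u_\alpha=G\circ\alpha,\qquad \mu_\alpha=dd^cu_\alpha,\qquad K_\alpha=\{u_\alpha=0\},\qquad J_\alpha=\partial K_\alpha.\]
The context will tell whether $G$ is $G_f$ or $G_g$. By the minimum principle, $J_\alpha$ is the support of $\mu_\alpha$. Since $u_\alpha$ is continuous, $\mu_\alpha$ gives no mass to polar sets, so $J_\alpha$ has no isolated points.

\subsection{Saddle points}\label{subs:saddle}
We may assume that $f$ has a saddle fixed point $p$. Let $\la$ be its unstable multiplier, and let $\psi_p\colon\cc\to W^u(p)\subset K^-$ be a parameterization with $f\circ\psi_p(\zeta)=\psi_p(\la\zeta)$. We abbreviate $u_{\psi_p}$ to $u_p$, and likewise for $\mu_p$, $K_p$ and $J_p$. Then $u_p\not\equiv0$ and $u_p(\la\zeta)=du_p(\zeta)$. Hence $u_p$ has polynomial growth and $0\in J_p$.

We use two results of Bedford, Lyubich and Smillie \cite[\S\S8--9]{BLS}. For the first one see also \cite[Lemma~5.1]{DL}.
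\begin{itemize}
\item[(S1)] Every point of $J_\alpha$ is a limit of parameters at which $\alpha$ meets $W^s(p)$ transversally.
\item[(S2)] There are a compact family $(\Delta_s)_{s\in\Sigma}$ of disjoint holomorphic graphs in a bidisk, and a positive measure $\nu\neq0$ on $\Sigma$, with the following properties:
\begin{itemize}
\item $\int[\Delta_s]\,d\nu(s)\leq T^+$;
\item $Df^n(v)\to0$ for every vector $v$ tangent to some $\Delta_s$;
\item each $\Delta_s$ is a $C^1$ limit of disks contained in $W^s(p)$;
\item on some disk $D_*\Subset\cc$, every holomorphic map close enough to $\psi_p$ meets each $\Delta_s$ transversally.
\end{itemize}
\end{itemize}
In (S2), the $\Delta_s$ are the local stable manifolds of a Pesin box of the equilibrium measure. It is shown in \cite{BLS} that $W^u(p)$ (resp.\ $W^s(p)$) crosses the stable (resp.\ unstable) manifold of almost every point transversally. This gives the last property after shrinking $\Sigma$. It gives the third one by the inclination lemma along backward returns to the box.

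We need the inclination lemma at $p$ in the following uniform form (compare \cite[\S4]{DF}).

\begin{lem}\label{lem:inclination}
Suppose that $\alpha$ meets $W^s(p)$ transversally at the parameter $t$, and that $\alpha_k\to\alpha$ near $t$. Let $t_k\to t$ be the parameter at which $\alpha_k$ meets the local branch of $W^s(p)$ through $\alpha(t)$. There is a number $\kappa=\kappa(\alpha,t)\neq0$ such that, whenever $j_k\to\infty$,
\[f^{j_k}\circ\alpha_k(t_k+\la^{-j_k}\zeta)\longrightarrow\psi_p(\kappa\zeta)\]
locally uniformly on $\cc$. Moreover $\kappa(\alpha_k,t_k)\to\kappa(\alpha,t)$, and $t\in J_\alpha$.
\end{lem}

\begin{proof}
Straighten the local invariant manifolds of $p$. This gives coordinates in which $\psi_p(\zeta)=(\zeta,0)$ and
\[f(\xi,\eta)=\big(\la\xi(1+\eta A(\xi,\eta)),\ \eta A'(\xi,\eta)\big),\qquad\abs{A'}\leq\theta<1.\]
After applying an iterate of $f$, we have $\alpha(t)=(0,\eta^*)$ with $\eta^*$ small. If $\la^j\xi_0$ and $\eta_0$ are small, the orbit $(\xi_i,\eta_i)$ stays in the chart until time $j$, with
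\[\abs{\eta_i}\leq\theta^i\abs{\eta_0},\qquad \xi_j=\la^j\xi_0\prod_{i<j}\big(1+\eta_iA(\xi_i,\eta_i)\big).\]
When $j\to\infty$ and $(\xi_0,\eta_0)\to(0,\eta^*)$, the product tends to the corresponding infinite product $\Pi(\eta^*)\neq0$ along the orbit of $(0,\eta^*)$. This proves the convergence for small $\zeta$, with $\kappa=\Pi(\eta^*)\,(\xi\circ\alpha)'(t)$. Composing with iterates of $f$ extends it to $\cc$. The continuity of $\kappa$ is clear from the formula. Finally $t\in J_\alpha$, because $u_\alpha(t)=0$ and $u_p\not\equiv0$.
\end{proof}

The next lemma explains why there are no exceptional maps. It is close in spirit to the nonexistence of smooth Julia sets \cite{BK}.

\begin{lem}\label{lem:flat}
\begin{enumerate}
\item There is no $\tau\neq0$ such that $J_p+\tau$ and $J_p-\tau$ are both contained in $K_p$.
\item If $J_p$ is contained in a line, then $\abs\la>d$.
\end{enumerate}
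\end{lem}

\begin{proof}
We first show that if either assertion fails, then after a rotation of the variable
\begin{equation}\label{eq:flat}
u_p=c_+\max(\im\zeta,0)+c_-\max(-\im\zeta,0),\qquad c_+>0,\ c_-\geq0.
\end{equation}

Suppose that (1) fails. By invariance, $J_p\pm\tau_i\subset K_p$ for all $\tau_i=\tau\la^{-i}$. Rotate so that $1$ is a cluster value of $\tau_i/\abs{\tau_i}$. Let $z\notin K_p$, and let $w\in J_p$ be a point of $K_p$ nearest to $z$. Then $\abs{z-w\pm\tau_i}\geq\abs{z-w}$ for all $i$, so $z-w$ is purely imaginary. The horizontal derivative of the locally Lipschitz function $\dist(\cdot,K_p)^2$ therefore vanishes almost everywhere, and $K_p$ is a union of horizontal lines. Since $u_p$ has polynomial growth, the Phragm\'en--Lindel\"of principle shows that no component of $\cc\setminus K_p$ is a strip. So these components are half-planes, and by invariance under $\la$ they are bounded by $\re$. This yields \eqref{eq:flat}.

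Suppose that (2) fails, so that $J_p\subset\re$ and $\abs\la\leq d$. Then $\la$ is real, and $u_p$ is nonnegative and harmonic on both half-planes. By the Herglotz representation, $\int_\re u_p(x)(1+x^2)\inv dx<\infty$. As $u_p(\la^2x)=d^2u_p(x)$, this forces $u_p=0$ on $\re$, and \eqref{eq:flat} follows again.

Now assume \eqref{eq:flat}, and fix $n\in\zz$. High up in the upper half-plane, \eqref{eq:bottcher} shows that $\varphi_n\circ\psi_p=b_ne^{-ic_+D_n\zeta}$ for some constant $b_n\neq0$. There is a similar formula in the lower half-plane if $c_->0$. By \eqref{eq:growth} and \eqref{eq:bottcher}, for a suitable constant $b'_n$ the entire function
\[x_n\circ\psi_p-b_ne^{-ic_+D_n\zeta}-b_n'e^{ic_-D_n\zeta}\]
is bounded, hence constant. Every $x_n$ is a polynomial in $x_0$ and $x_{-1}$, and distinct exponentials are linearly independent. So all the numbers $c_+D_n$ lie in the subgroup of $\re$ generated by $c_\pm D_0$ and $c_\pm D_{-1}$. But a finitely generated subgroup of $\re$ cannot contain $c_+d^{-j}$ for every $j$.
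\end{proof}

\subsection{Zooming at a typical point}

\begin{lem}\label{lem:zoom}
Suppose that $\mu_\alpha=\alpha^*T^+_f$ and $\mu_\beta=\beta^*T_g^+$ are not mutually singular. For $\min(\mu_\alpha,\mu_\beta)$-almost every $t$ there are sequences $r_k\to0$ and $n_k,m_k\to\infty$ such that
\[\alpha_k(\zeta)=f^{n_k}\circ\alpha(t+r_k\zeta)\quad\text{and}\quad\beta_k(\zeta)=g^{m_k}\circ\beta(t+r_k\zeta)\]
converge locally uniformly to maps $\psi_1\colon\cc\to K_f^-$ and $\psi_2\colon\cc\to K_g^-$. These satisfy $\mu_{\psi_2}=c\mu_{\psi_1}\neq0$ for some $c>0$.
\end{lem}

\begin{proof}
By the Besicovitch differentiation theorem, almost every $t$ lies in $J_\alpha\cap J_\beta$ and satisfies, for some $\rho>0$ and as $r\to0$,
\begin{equation}\label{eq:lebesgue}
\abs{\mu_\beta-\rho\mu_\alpha}(D(t,r))=o\big(\mu_\alpha(D(t,r))\big),\qquad \mu_\alpha(D(t,r))\geq r^3.
\end{equation}
Let $M(r)$ be the supremum of $u_\alpha+u_\beta$ on $D(t,r)$, for $r\leq r_0$. Then $M(r)\to0$, and Jensen's formula gives $\mu_\alpha(D(t,r/2))\leq CM(r)$. Hence $r^{-4}M(r)\to\infty$. We can thus find $r_k\to0$ such that the maximum of $r^{-4}M(r)$ on $[r_k,r_0]$ is attained at $r_k$. This means that
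\[M(Rr_k)\leq R^4M(r_k)\quad\text{for }1\leq R\leq r_0/r_k.\]

Choose $n_k$ and $m_k$ with $d_f^{n_k}M(r_k)\in[1,d_f)$ and $d_g^{m_k}M(r_k)\in[1,d_g)$. The Green functions of $\alpha_k$ and $\beta_k$ are locally bounded. After extraction, these maps converge to entire maps $\psi_1$ and $\psi_2$, and $\rho\, d_g^{m_k}/d_f^{n_k}$ converges to some $c>0$. The limits take values in $K_f^-$ and $K_g^-$ because $n_k,m_k\to\infty$. By \eqref{eq:lebesgue} we have $\mu_{\psi_2}=c\mu_{\psi_1}$. Finally, $u_{\psi_1}+u_{\psi_2}$ is nonnegative, vanishes at $0$, and is not identically zero. So it is not harmonic, and the two measures are nonzero.
\end{proof}

\subsection{Algebraization}
Let $\bb=\pp(T\cc^2)\simeq\cc^2\times\pp^1$, on which $f$ acts by an automorphism. We call a subset \emph{periodic} if it is invariant under an iterate.

\begin{lem}\label{lem:invariant}
\begin{enumerate}
\item A periodic proper algebraic subset of $\cc^2$ is finite.
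\item Let $Z$ be an irreducible surface with an automorphism, and let $\pi\colon Z\to\cc^2$ be a dominant morphism semiconjugating it to an iterate of $f$. Then $\pi$ is an isomorphism over the complement of a finite set.
\item The only periodic algebraic subset of $\bb$ which dominates $\cc^2$ is $\bb$.
\item Periodic points are Zariski dense in $\cc^2$ and in $\bb$.
\end{enumerate}
\end{lem}

\begin{proof}
Assertion (1) is the nonexistence of invariant algebraic curves \cite{BS1}.

For (2), consider the largest Zariski open set over which $\pi$ is a finite unramified covering. It is nonempty and periodic, so its complement is finite by (1). It is therefore simply connected, and the covering has degree $1$.

For (3), a proper subset of this kind would have a periodic irreducible component of dimension $2$ dominating $\cc^2$. By (2), this component defines an algebraic foliation invariant under an iterate of $f$. Brunella \cite{brunella} proved that a loxodromic automorphism preserves no algebraic foliation.

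Since $f$ has infinitely many periodic points, each with an eigendirection, (4) follows from (1) and (3).
\end{proof}

\begin{prop}\label{prop:algebraization}
Let $\psi_1\colon\cc\to K_f^-$ and $\psi_2\colon\cc\to K_g^-$ be nonconstant holomorphic maps. Suppose that, for some $\abs\la>1$ and $c>0$,
\[f\circ\psi_1(\zeta)=\psi_1(\la\zeta),\qquad g\circ\psi_2(\zeta)=\psi_2(\la\zeta),\qquad G_g\circ\psi_2=c\,G_f\circ\psi_1.\]
Then there is a polynomial automorphism $h$ such that $\psi_2=h\circ\psi_1$ and $h\circ f=g\circ h$.
\end{prop}

\begin{proof}
Write $\Psi=(\psi_1,\psi_2)=(x,y,X,Y)$, $F=(f,g)$ and $u=G_f\circ\psi_1$. Then $u\not\equiv0$ and $u(\la\zeta)=du(\zeta)$, where $d=d_f=d_g$.

\medskip
\noindent{\bf Step 1:} $\Psi$ satisfies a nontrivial algebraic differential equation, homogeneous in $\Psi'$.

We begin with a bound on $\Psi'$. By \eqref{eq:growth}, $\norm{DF(\Psi(\la^{-i}\zeta))}\leq C\exp(Cd^{-i}u(\zeta))$. Apply the chain rule to $\Psi(\zeta)=F^j\circ\Psi(\la^{-j}\zeta)$, where $j\geq0$ is the least integer with $\abs{\la^{-j}\zeta}\leq1$. We obtain a constant $A$ such that
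\begin{equation}\label{eq:derivative}
\norm{\Psi'(\zeta)}\leq C(1+\abs\zeta)^Ae^{Au(\zeta)}.
\end{equation}

On the set $\{u>R_0\}$, with $R_0$ large, put
\[s=\Big(\frac1x,\frac yx,\frac1X,\frac YX\Big),\qquad w=\Big(\frac{x'}x,\frac{y'}x,\frac{Y'}X,\frac{X'}X\Big).\]
By \eqref{eq:bottcher} we have $\norm s\leq Ce^{-\e u}$, where $\e=\min(1,c)/2$. Let $\varphi_f$ and $\varphi_g$ be the B\"ottcher functions for $n=0$. Applying $\partial$ to the identity $\log\abs{\varphi_g\circ\psi_2}=c\log\abs{\varphi_f\circ\psi_1}$ gives
\[(\log\varphi_g\circ\psi_2)'=c\,(\log\varphi_f\circ\psi_1)'.\]
By \eqref{eq:bottcher}, this is a linear relation between the $w_i$ whose coefficients are holomorphic in $s$. The coefficient of $w_4$ equals $1$ at $s=0$. Hence
\begin{equation}\label{eq:relation}
w_4=B_1(s)w_1+B_2(s)w_2+B_3(s)w_3,
\end{equation}
where the $B_i$ are holomorphic near $0\in\cc^4$.

Fix an integer $L$ with $L\e\geq2(1+c)+A+1$. Consider the polynomials $Q(s,w)$ which have degree at most $N$ in $s$ and are homogeneous of degree $N$ in $w$. They form a space of dimension $\binom{N+4}4\binom{N+3}3\asymp N^7$. Substituting \eqref{eq:relation} turns $Q$ into a form of degree $N$ in $(w_1,w_2,w_3)$ whose coefficients are power series in $s$. Requiring these series to vanish to order $LN$ imposes $\binom{N+2}2\binom{LN+3}4=O(N^6)$ linear conditions. So for large $N$ there is a solution $Q\neq0$.

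The expression $(xX)^{2N}Q(s,w)$ is a nonzero polynomial in the eight variables $(\Psi,\Psi')$, homogeneous in $\Psi'$. Evaluating it along $\Psi$ gives an entire function $E$. On $\{u>R_0\}$, the choice of $Q$ and $L$ together with \eqref{eq:growth} and \eqref{eq:derivative} gives
\[\abs{E(\zeta)}\leq C(1+\abs\zeta)^{AN}e^{-u(\zeta)}.\]
The same bound holds on $\{u\leq R_0\}$, where $\Psi$ is bounded. Thus $E$ is a polynomial. If $u(\zeta_0)>0$, then $E(\la^j\zeta_0)\to0$ as $j\to\infty$. Therefore $E\equiv0$.

\medskip
\noindent{\bf Step 2:} the Zariski closure $Z$ of $\Psi(\cc)$ is a surface.

The Zariski closures of $\Psi(\cc)$ and of its various lifts are irreducible and invariant. We shall use the following remark three times. If such a variety dominates a first factor equal to $\cc^2$ or $\bb$, then by Lemma~\ref{lem:invariant}(4) there is a periodic point in any prescribed dense open subset of that factor. The fiber over this point is periodic for $g$.

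By Lemma~\ref{lem:invariant}(1), $Z$ dominates both factors, and by the remark its general fiber is finite or equal to $\cc^2$. So it suffices to exclude the case $Z=\cc^4$.

Assume that $Z=\cc^4$. Lift $\psi_1$ and $\psi_2$ to $\bb$ by their tangent directions, and let $W'\subset\bb\times\cc^2$ and $W\subset\bb\times\bb$ be the resulting Zariski closures. Both dominate the first factor, by Lemma~\ref{lem:invariant}(3). Since $\dim W'\geq4$, the general fiber of $W'$ is infinite, and the remark gives $W'=\bb\times\cc^2$. The general fiber of $W$ then dominates $\cc^2$, and the remark gives $W=\bb\times\bb$.

It follows that the Zariski closure of the lift of $\Psi$ to $\pp(T\cc^4)$ has dimension at least $6$. By Step~1 it is a hypersurface. Its irreducible equation is a symmetric differential $S$ with polynomial coefficients. The degree $M$ of $S$ in the differentials is positive, because $Z=\cc^4$. By invariance, $S$ is an eigenvector of $F^*$.

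Take a nonzero component of $S$ of bidegree $(i,M-i)$ with respect to the two factors. It is again an eigenvector. Exchanging $f$ and $g$ if necessary, we may assume that $i\geq1$. Write this component as $\sum_jS_j\otimes S'_j$ with the least possible number of terms. The $S_j$ span a finite-dimensional $f^*$-invariant space of symmetric differentials of degree $i$ on $\cc^2$. The zero locus of an eigenvector in this space is an invariant hypersurface of $\bb$ which dominates $\cc^2$. This contradicts Lemma~\ref{lem:invariant}(3).

\medskip
\noindent{\bf Step 3:} conclusion.

Apply Lemma~\ref{lem:invariant}(2) to both projections of $Z$. It shows that $Z$ is the graph of a birational map $h$ such that $h$ and $h\inv$ are regular outside finite sets. Hence both are polynomial. We have $\psi_2=h\circ\psi_1$ by the definition of $Z$, and $h\circ f=g\circ h$ because $Z$ is invariant.
\end{proof}

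\subsection{Conclusion of the proof of Theorem~\ref{thm:measures}}
We take Theorem~\ref{thm:levin} for granted; its proof uses nothing from this section beyond Lemma~\ref{lem:zoom}. Let $\alpha_k\to\psi_1$ and $\beta_k\to\psi_2$ be given by that lemma. Then $J_{\psi_1}=J_{\psi_2}$, and the function $H=u_{\psi_2}-cu_{\psi_1}$ is harmonic on $\cc$ and vanishes on $J_{\psi_1}$.

\medskip
\noindent{\bf Step 1:} zooming at a saddle.

By (S1), choose $t\in J_{\psi_1}$ at which $\psi_1$ meets $W^s(p)$ transversally. If $H\not\equiv0$, we may also require that $\nabla H(t)\neq0$. Put $\phi_j(\zeta)=t+\la^{-j}\zeta/\kappa(\psi_1,t)$. By Lemma~\ref{lem:inclination},
\[f^j\circ\psi_1\circ\phi_j\longrightarrow\psi_p.\]
If $H\not\equiv0$, then near $t$ the set $J_{\psi_1}$ lies in a smooth curve. Passing to the limit, $J_p$ lies in a line, and Lemma~\ref{lem:flat}(2) gives $\abs\la>d_f$. So in all cases $d_f^{\,j}\,H\circ\phi_j\to0$.

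Choose $l_j$ with $d_g^{\,l_j}/d_f^{\,j}\in[1,d_g)$. Along a subsequence,
\[g^{l_j}\circ\psi_2\circ\phi_j\longrightarrow\psi,\]
where $\psi\colon\cc\to K_g^-$ satisfies $G_g\circ\psi=c'u_p$ for some $c'>0$.

\medskip
\noindent{\bf Step 2:} the limit is periodic.

For $n\geq0$, choose $m(n)$ with $d_f^{\,n}/d_g^{\,m(n)}\in[1,d_g)$. The Green functions of the maps $\zeta\mapsto g^{-m(n)}\circ\psi(\la^n\zeta)$ are multiples of $u_p$, by factors bounded away from $0$ and $\infty$. So these maps form a normal family, their slice measures all have support $J_p$, and their limits have nonzero slice measure.

Apply Theorem~\ref{thm:levin} to consecutive terms of a convergent subsequence. We find that two of these maps coincide, so that
\[\psi(\la^a\zeta)=g^b\circ\psi(\zeta)\]
for some $a\geq1$ and $b\in\zz$. Comparing Green functions gives $d_f^{\,a}=d_g^{\,b}$, hence $b\geq1$. Proposition~\ref{prop:algebraization}, applied to $f^a$ and $g^b$, now provides an automorphism $h_0$ with
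\[\psi=h_0\circ\psi_p\quad\text{and}\quad h_0\circ f^a=g^b\circ h_0.\]
This proves the first assertion of the theorem.

\medskip
\noindent{\bf Step 3:} undoing the two zooms.

Note that $h_0(K_f^+)=K_g^+$. The maps $h_0\circ f^j\circ\psi_1\circ\phi_j$ and $g^{l_j}\circ\psi_2\circ\phi_j$ both converge to $\psi$, and their slices of $T_g^+$ have the same support. By Theorem~\ref{thm:levin} they are equal for some $j$. Thus $\psi_2=h_1\circ\psi_1$, where $h_1=g^{-l_j}\circ h_0\circ f^j$ also conjugates $f^a$ to $g^b$.

Assume finally that $J_\alpha=J_\beta$. The same argument then applies to $h_1\circ\alpha_k$ and $\beta_k$, which both converge to $\psi_2$. For large $k$ we obtain $\beta=h\circ\alpha$ with $h=g^{-m_k}\circ h_1\circ f^{n_k}$, first on an open set and then on $\dd$. \qed

\section{Finiteness of local symmetries}\label{sec:levin}

In this section we prove Theorem~\ref{thm:levin}. We keep the notation of \S\ref{subs:saddle}.

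\subsection{Intersections with stable manifolds}
The first lemma adapts Levin's argument \cite{levin}.

\begin{lem}\label{lem:same}
Suppose that $\alpha_k$ and $\beta_k$ converge to a map $\psi$ which meets $W^s(p)$ transversally at $t$, and that $J_{\alpha_k}=J_{\beta_k}$. Let $t_k$ and $t_k'$ be the parameters near $t$ at which $\alpha_k$ and $\beta_k$ meet the local branch of $W^s(p)$ through $\psi(t)$. Then $t_k=t_k'$ for large $k$.
\end{lem}

\begin{proof}
Let $\kappa=\kappa(\psi,t)$. If the conclusion fails, then along a subsequence we can choose $j_k\to\infty$ such that $\kappa\la^{j_k}(t'_k-t_k)\to\tau\neq0$. By Lemma~\ref{lem:inclination},
\[f^{j_k}\circ\alpha_k(t_k+\la^{-j_k}\zeta/\kappa)\to\psi_p(\zeta),\qquad f^{j_k}\circ\beta_k(t_k+\la^{-j_k}\zeta/\kappa)\to\psi_p(\zeta-\tau).\]
Suppose that $u_p(w-\tau)>0$. Then the Green functions of the second sequence are eventually harmonic in a fixed neighborhood of $w$. Since the supports agree, the same holds for the first sequence, so $w\notin J_p$. This shows that $J_p-\tau\subset K_p$. By symmetry $J_p+\tau\subset K_p$, which contradicts Lemma~\ref{lem:flat}(1).
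\end{proof}

The next fact belongs to the laminar theory of \cite{BLS}. We derive it from (S2) for completeness.

\begin{lem}\label{lem:ae}
For $\mu_\alpha$-almost every $t$, there exist $n\geq0$ and $s\in\Sigma$ such that $\alpha$ meets $f^{-n}(\Delta_s)$ transversally at $t$.
\end{lem}

\begin{proof}
Let $E$ be the set of these parameters, and suppose that its complement has positive measure. Apply Lemma~\ref{lem:zoom}, with $g=f$ and $\beta=\alpha$, at a density point $t$ of the complement. We get $\alpha_k\to\psi_1$. The sets $E_k=\{\zeta:t+r_k\zeta\in E\}$ satisfy $\mu_{\alpha_k}(E_k\cap D)\to0$ for every bounded disk $D$.

By (S1) and Lemma~\ref{lem:inclination}, there are an integer $j$ and an affine map $\phi$ such that $f^j\circ\psi_1\circ\phi$ is as close as we wish to $\psi_p$ on $D_*$. So for large $k$, the map $f^j\circ\alpha_k\circ\phi$ meets every $\Delta_s$ transversally. Slicing the inequality $\int[\Delta_s]\,d\nu\leq T^+$ along this map gives
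\[d^{\,j}\mu_{\alpha_k}(E_k\cap\phi(D_*))\geq\nu(\Sigma),\]
a contradiction.
\end{proof}

\subsection{The stable direction is not holomorphic}
The idea behind the next proposition is that a holomorphic vector field grows on average at least like $d^n$, unless it is tangent to the fibers of the B\"ottcher function. This is reminiscent of the formula for the Lyapunov exponent in \cite{BS5}.

\begin{prop}\label{prop:vector}
Let $\psi$ be a holomorphic map from a disk to $\cc^2$ with $\mu_\psi\neq0$, and let $V$ be a holomorphic vector field along $\psi$. If $\sup_{n\geq0}\norm{Df^n(V(\zeta))}<\infty$ for $\mu_\psi$-almost every $\zeta$, then $V\equiv0$.
\end{prop}

\begin{proof}
Write $u=u_\psi$ and $K=K_\psi$. Choose disks $D\Subset D'$, relatively compact in the domain, with $\mu_\psi(D)>0$. We regard $x_n$ as a function of $\zeta$, and we put $v_n=dx_n(V)$. These holomorphic functions satisfy
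\begin{equation}\label{eq:linearized}
v_{n+1}=P_n'(x_n)v_n-a_nv_{n-1}.
\end{equation}
By \eqref{eq:growth} we have $\abs{P_n'(x_n)}\leq Ce^{(D_{n+1}-D_n)u}$. So by induction, for $n\geq1$,
\begin{equation}\label{eq:upper}
\abs{v_n}\leq C^ne^{D_nu}\quad\text{on }\overline D.
\end{equation}

The function $\Phi=2\,\partial G(V)$ is holomorphic on $\{u>0\}$. Where $D_nu\geq R$, differentiating \eqref{eq:bottcher} and using $A_n(0,\cdot)=0$ gives
\[D_n\Phi=\frac{v_n}{x_n}\big(1+O(1/x_n)\big)+O\big(v_{n-1}/x_n^2\big).\]
We bound $v_{n-1}$ by \eqref{eq:upper}, recalling that $D_{n-1}\leq D_n/2$. Increasing $R$ if necessary, we get
\begin{equation}\label{eq:asymptotic}
v_n=D_n\Phi\,x_n\big(1+O(1/x_n)\big)+O\big(C^ne^{-D_nu/2}\big)\quad\text{on }\overline D\cap\{D_nu\geq R\}.
\end{equation}

\medskip
\noindent{\bf Step 1:} $\Phi$ vanishes on $D\setminus K$.

Suppose that $\Phi(z_0)\neq0$ for some $z_0\in D\setminus K$. Let $\omega$ be the harmonic measure of $D\setminus K$ seen from $z_0$. Since $K\cap D$ is not polar, $\omega(K)>0$.

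We claim that $\omega|_K\leq C\mu_\psi$. Let $\gamma$ be the Green function of $D'\setminus K$ with pole at $z_0$, extended by zero. By the maximum principle, $\gamma\leq Cu$ outside a small disk around $z_0$. Away from that disk, $Cu-\gamma$ is continuous and nonnegative, vanishes on $K$, and is harmonic off $K$. It is therefore subharmonic there, so $dd^c\gamma\leq C\mu_\psi$ on $K\cap D'$. On this set $dd^c\gamma$ is the harmonic measure of $D'\setminus K$, which dominates $\omega$. The claim follows.

Now consider
\[h_n=\frac1n\big(\log\abs{v_n}-D_nu\big),\qquad \chi=\lim_{n\to\infty}\frac1n\log D_n=\frac{\log d}{\ell}>0.\]
The functions $h_n$ are subharmonic on $D\setminus K$, and by \eqref{eq:upper} they are uniformly bounded above on $\overline D$. By \eqref{eq:asymptotic}, $\limsup h_n\leq\chi$ on $\overline D\setminus K$, and $h_n(z_0)\to\chi$. By the hypothesis and the claim, $\limsup h_n\leq0$ at $\omega$-almost every point of $K$. The inequality $h_n(z_0)\leq\int h_n\,d\omega$ and Fatou's lemma then give
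\[\chi\leq\chi\,(1-\omega(K)),\]
which is absurd.

\medskip
\noindent{\bf Step 2:} superexponential decay.

Since $\Phi=0$, the estimates \eqref{eq:upper} and \eqref{eq:asymptotic} give $\abs{v_n}\leq C^ne^{-D_nu/2}$ throughout $D$. In particular $\abs{v_n}\leq C^n$ on $D$, and $\abs{v_n}\leq C^ne^{-\e D_n}$ on some smaller disk, with $\e>0$. By the two constants theorem, for each $\zeta\in D$ there is $\e(\zeta)>0$ such that
\[\abs{v_n(\zeta)}\leq C^ne^{-\e(\zeta)D_n}.\]
If $\zeta\in K$, the coefficients in \eqref{eq:linearized} are bounded. Solving the recursion backwards, we get
\[\norm{V(\zeta)}\leq C^n\big(\abs{v_n(\zeta)}+\abs{v_{n-1}(\zeta)}\big).\]
The right hand side tends to $0$, because $D_n\geq2^n$. So $V$ vanishes on $K\cap D$, hence everywhere.
\end{proof}

\subsection{Conclusion of the proof of Theorem~\ref{thm:levin}}
By (S1), the map $\psi$ meets $W^s(p)$ transversally at some parameter. By Lemma~\ref{lem:same}, for large $k$ the maps $\alpha_k$ and $\beta_k$ meet $W^s(p)$ transversally at a common nearby parameter $t_k$. Put $\kappa_k=\kappa(\alpha_k,t_k)$ and
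\[\alpha_{k,j}(\zeta)=f^j\circ\alpha_k(t_k+\la^{-j}\zeta/\kappa_k),\qquad\beta_{k,j}(\zeta)=f^j\circ\beta_k(t_k+\la^{-j}\zeta/\kappa_k).\]
By Lemma~\ref{lem:inclination}, as $j\to\infty$ we have $\alpha_{k,j}\to\psi_p$ and $\beta_{k,j}\to\psi_p(\rho_k\,\cdot)$, where $\rho_k\to1$.

\medskip
\noindent{\bf Step 1:} $\rho_k=1$ for large $k$.

By (S1), choose $\zeta_1\neq0$ at which $\psi_p$ meets $W^s(p)$ transversally. The maps $\alpha_{k,j}$ and $\beta_{k,j}$ meet the corresponding branch of $W^s(p)$ at parameters which tend to $\zeta_1$ and $\zeta_1/\rho_k$ as $j\to\infty$. Suppose that $\rho_k\neq1$ for infinitely many $k$. For these $k$, choose $j=j(k)$ so large that the two parameters differ and that both sequences converge to $\psi_p$. This contradicts Lemma~\ref{lem:same}.

\medskip
\noindent{\bf Step 2:} construction of a vector field.

Fix a large $k$, and assume by contradiction that $\alpha_k\neq\beta_k$. From now on we write $A_j=\alpha_{k,j}$ and $B_j=\beta_{k,j}$. Both sequences converge to $\psi_p$, and
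\[A_{j+1}(\la\zeta)=f\circ A_j(\zeta),\qquad B_{j+1}(\la\zeta)=f\circ B_j(\zeta).\]
Let $\e_j=\max_{\abs\zeta\leq1}\norm{B_j-A_j}>0$. For $j\geq j_0$, the images of the closed unit disk lie in a fixed ball, on which $f$ and $f\inv$ are Lipschitz. Hence
\[\max_{\abs\zeta\leq\abs\la^{j_0-j}}\norm{B_{j_0}-A_{j_0}}\leq C^{j-j_0}\e_j.\]
Since $B_{j_0}-A_{j_0}$ vanishes to finite order at $0$, the sequence $(\e_j)$ decays at most exponentially. So there is a constant $C$ such that $\e_{j-1}\leq C\e_j$ for infinitely many $j$.

For these $j$, the maps $(B_j-A_j)/\e_j$ are uniformly bounded on $D(0,\abs\la)$, and have norm $1$ on the closed unit disk. A subsequence converges to a nonzero holomorphic vector field $V$ along $\psi_p|_{D(0,\abs\la)}$.

\medskip
\noindent{\bf Step 3:} $V$ points in the stable direction.

Suppose that $\psi_p$ meets $W^s(p)$ transversally at some $\zeta\in D(0,\abs\la)$. By Lemma~\ref{lem:same}, there are parameters $\zeta_j\to\zeta$ such that $A_j(\zeta_j)$ and $B_j(\zeta_j)$ both lie on the local branch of $W^s(p)$ through $\psi_p(\zeta)$. Therefore $V(\zeta)$ is tangent to $W^s(p)$.

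By Lemma~\ref{lem:ae}, at $\mu_p$-almost every $\zeta\in D(0,\abs\la)$ the map $\psi_p$ meets some $f^{-n}(\Delta_s)$ transversally. By (S2), this disk is a $C^1$ limit of disks in $W^s(p)$, and these meet $\psi_p$ transversally at parameters tending to $\zeta$. By continuity $V(\zeta)$ is tangent to $f^{-n}(\Delta_s)$, so $Df^i(V(\zeta))\to0$ as $i\to\infty$. Proposition~\ref{prop:vector} gives $V\equiv0$, which is the desired contradiction. \qed

\section{From filled Julia sets to slice measures}\label{sec:sets}

It remains to see that the set $K_\alpha$ determines the class of the measure $\mu_\alpha$. For polynomials in one variable this is studied in \cite[\S4]{DFG}, under topological assumptions. Since we know the filled set, and not only its boundary, an elementary argument suffices.

\begin{lem}\label{lem:equivalent}
Let $u_1$ and $u_2$ be continuous nonnegative functions on $\dd$ which have the same zero set $K$ and are harmonic outside $K$. Then $dd^cu_1$ and $dd^cu_2$ are equivalent positive measures.
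\end{lem}

\begin{proof}
We repeatedly use the following fact: a continuous nonnegative function which vanishes on $K$ and is harmonic off $K$ is subharmonic.

Fix a disk $D\Subset\dd$. For $N\geq1$, let $w_N$ solve the Dirichlet problem on $D\setminus K$ with boundary values $\min(u_1,Nu_2)$, and extend it by zero on $K$. Then $0\leq w_N\leq\min(u_1,Nu_2)$, so $w_N$ is continuous on $D$. The boundary values increase to those of $u_1$, hence $w_N$ increases to $u_1$.

The fact above applies to $w_N$, to $w_{N+1}-w_N$ and to $Nu_2-w_N$. So the positive measures $dd^cw_N$ increase to $dd^cu_1$ on $D$, and $dd^cw_N\leq N\,dd^cu_2$. Thus $dd^cu_1$ is absolutely continuous with respect to $dd^cu_2$. We conclude by symmetry.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sets}]
The set $K_\alpha=K_\beta$ has nonempty boundary in $\dd$, so $\mu_\alpha$ and $\mu_\beta$ are nonzero and have the same support. They are equivalent by Lemma~\ref{lem:equivalent}. Theorem~\ref{thm:measures} applies.
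\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:open}]
Take a ball $B\subset U$ centered at a point $z\in J_f^+$. Uncountably many lines $L$ through $z$ meet $B\setminus K_f^+$. For each of them, Theorem~\ref{thm:sets} shows that $\sigma$ coincides on $L\cap B$ with an automorphism $h_L$ conjugating an iterate of $f$ to an iterate of $g$. There are only countably many such automorphisms, because the centralizer of a loxodromic automorphism is countable \cite{lamy}. So infinitely many lines give the same automorphism $h$. Each homogeneous term of the Taylor expansion of $\sigma-h$ at $z$ vanishes on infinitely many lines, hence $\sigma=h$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:reversible}]
We apply Theorem~\ref{thm:measures} to the automorphisms $f\inv$ and $f$. In case (1), $\alpha$ is a parameterization of the stable disk and $\beta=\sigma\circ\alpha$. In case (2), $\alpha=\beta$ is the given disk. We obtain an automorphism $h$ with $\beta=h\circ\alpha$ and $h\circ f^{-a}=f^b\circ h$. Comparing dynamical degrees gives $a=b$. This proves (1).

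In case (2), $h$ fixes $\alpha(\dd)$ pointwise, and $h^2$ commutes with $f^a$. The fixed point set of $h^2$ is thus an infinite algebraic set invariant under $f^a$. By Lemma~\ref{lem:invariant}(1) it is the whole plane. Since $f^{-a}\neq f^a$, the map $h$ is not the identity, so it is an involution.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BK} E.~Bedford and K.~Kim, \emph{No smooth Julia sets for polynomial diffeomorphisms of $\cc^2$ with positive entropy}, J. Geom. Anal. 27 (2017).

\bibitem{BLS} E.~Bedford, M.~Lyubich and J.~Smillie, \emph{Polynomial diffeomorphisms of $\cc^2$. IV: The measure of maximal entropy and laminar currents}, Invent. Math. 112 (1993), 77--125.

\bibitem{BS1} E.~Bedford and J.~Smillie, \emph{Polynomial diffeomorphisms of $\cc^2$: currents, equilibrium measure and hyperbolicity}, Invent. Math. 103 (1991), 69--99.

\bibitem{BS5} E.~Bedford and J.~Smillie, \emph{Polynomial diffeomorphisms of $\cc^2$. V: Critical points and Lyapunov exponents}, J. Geom. Anal. 8 (1998), 349--383.

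\bibitem{brunella} M.~Brunella, \emph{Minimal models of foliated algebraic surfaces}, Bull. Soc. Math. France 127 (1999), 289--305.

\bibitem{CD} S.~Cantat and R.~Dujardin, \emph{Holomorphically conjugate polynomial automorphisms of $\cc^2$ are polynomially conjugate}, Bull. Lond. Math. Soc. 56 (2024).

\bibitem{dujardin} R.~Dujardin, \emph{Polynomial automorphisms of $\cc^2$ with the same equilibrium measure}, arXiv:2610.37600.

\bibitem{DF} R.~Dujardin and C.~Favre, \emph{The dynamical Manin--Mumford problem for plane polynomial automorphisms}, J. Eur. Math. Soc. 19 (2017), 3421--3465.

\bibitem{DFG} R.~Dujardin, C.~Favre and T.~Gauthier, \emph{When do two rational functions have locally biholomorphic Julia sets?}, arXiv:2201.04116.

\bibitem{DL} R.~Dujardin and M.~Lyubich, \emph{Stability and bifurcations for dissipative polynomial automorphisms of $\cc^2$}, Invent. Math. 200 (2015), 439--511.

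\bibitem{FM} S.~Friedland and J.~Milnor, \emph{Dynamical properties of plane polynomial automorphisms}, Ergodic Theory Dynam. Systems 9 (1989), 67--99.

\bibitem{GZ} T.~Gauthier and Y.~Zhang, \emph{The dynamical Manin--Mumford conjecture for automorphisms of H\'enon type}, arXiv:2611.28843.

\bibitem{GG} M.~Green and P.~Griffiths, \emph{Two applications of algebraic geometry to entire holomorphic mappings}, The Chern Symposium 1979, Springer, 1980, 41--74.

\bibitem{HOV} J.~H. Hubbard and R.~W. Oberste-Vorth, \emph{H\'enon mappings in the complex domain. I: The global topology of dynamical space}, Publ. Math. IH\'ES 79 (1994), 5--46.

\bibitem{JX} Z.~Ji and J.~Xie, \emph{Local rigidity of Julia sets}, arXiv:2302.02562.

\bibitem{lamy} S.~Lamy, \emph{L'alternative de Tits pour $\mathrm{Aut}[\cc^2]$}, J. Algebra 239 (2001), 413--437.

\bibitem{levin} G.~Levin, \emph{Symmetries on Julia sets}, Math. Notes 48 (1990), 1126--1131.

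\bibitem{LP} G.~Levin and F.~Przytycki, \emph{When do two rational functions have the same Julia set?}, Proc. Amer. Math. Soc. 125 (1997), 2179--2190.

\bibitem{vigny} G.~Vigny, \emph{Rigidity of the Julia set for H\'enon--Sibony maps}, arXiv:2605.20935.

\end{thebibliography}

\end{document}
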